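\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\smallskip\par}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sI}{\mathscr I}
\newcommand{\sO}{\mathscr O}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rd}{\mathrm d}
\newcommand{\FF}[1]{\langle F_{#1}\wedge F_{#1}\rangle}
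\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\title{Formation of non-removable singularities of $G_2$--instantons\\ on a compact manifold with holonomy $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit a compact $7$--manifold with holonomy $G_2$ and a sequence of smooth $G_2$--instantons on a fixed $\SO(3)$--bundle over it whose limit has non-removable singularities.
The manifold is a twisted connected sum.
The singularities originate in a family of holomorphic vector bundles on one building block which degenerates to a reflexive sheaf.
No singular solution is glued: a degree argument based on $\pi_6(S^3)=\Z/12$ forces the singularities to form.
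\end{abstract}

{\small\noindent\textbf{Keywords:} \textit{$G_2$--instantons, formation of singularities, reflexive sheaves, twisted connected sums}\\
\textbf{MSC2020:} 53C07; 53C29, 14J60}

\section{Introduction}

This article shows that smooth $G_2$--instantons over a compact manifold with holonomy $G_2$ can converge to a connection with non-removable singularities.

Let $\phi$ be a torsion-free $G_2$--structure on a compact $7$--manifold and set $\psi:=*\phi$.
A connection $A$ is a $G_2$--instanton if $F_A\wedge\psi=0$.
Donaldson, Thomas and Segal \cite{DT,DS} proposed to extract invariants from the moduli spaces of these connections.
The main obstacle is compactness.
By work of Uhlenbeck, Nakajima \cite{Nak} and Tian \cite{Tian}, a sequence of $G_2$--instantons on a fixed bundle subconverges away from a closed set of codimension four.
Two things can go wrong on this set.
Energy can bubble off along associative submanifolds; Walpuski \cite{WalF} describes such degenerations, with a smooth limit.
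Or the limit can itself be singular.
In dimension four this is ruled out by Uhlenbeck's removable singularity theorem.
For Hermitian Yang--Mills connections on K\"ahler $3$--folds it does happen and is governed by reflexive sheaves \cite{BS,CS}; see \cite{Li,Chen} for explicit degenerations.
A product with a circle carries Calabi--Yau examples into dimension seven, but only with reduced holonomy.

Do non-removable singularities form when the holonomy is equal to $G_2$?
The natural place to look is a twisted connected sum \cite{Kov,CHNP}, where smooth $G_2$--instantons have been glued from holomorphic bundles over the building blocks \cite{SE,SEW,WalE,MNS}.
With singular $G_2$--instantons in mind, Jacob and Walpuski \cite{JW} extended the underlying existence theorem to reflexive sheaves.
However, Wang \cite{Wang} found that gluing these singular solutions meets an infinite-dimensional obstruction, unless every singular circle is modelled on the Fubini--Study connection.
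That model is topologically non-trivial on the linking $5$--sphere, so it is not the limit of smooth connections converging on this sphere.
To our knowledge, no example of singularity formation has been given with holonomy $G_2$.

\paragraph{Main result}
We answer the question affirmatively.

\begin{theorem}\label{main}
There are a compact, simply connected $7$--manifold $Y$, a torsion-free $G_2$--structure on $Y$ with holonomy equal to $G_2$, an $\SO(3)$--bundle $P\to Y$, and a sequence $(A_i)$ of smooth irreducible $G_2$--instantons on $P$ with the following property.
Outside a closed set $S$ of finite $3$--dimensional Hausdorff measure, $A_i$ converges smoothly, up to gauge transformations, to a $G_2$--instanton $A$ with
\[
  F_A\in L^2(Y)\quad\text{but}\quad F_A\notin L^{7/2}(Y).
\]
In particular, $A$ is not the restriction of a smooth connection on any bundle over $Y$.
\end{theorem}

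\begin{remark}
The $G_2$--structure does not vary along the sequence.
Thus, even for one fixed metric with holonomy $G_2$, the moduli space cannot be compactified by pairs consisting of a smooth instanton and an associative cycle.
\end{remark}

\begin{remark}
$Y$ is the twisted connected sum of a double cover of $\P^1\times\P^2$ and a blow-up of the quadric $3$--fold.
The conclusion holds for every sufficiently long neck.
There are two circles in $Y$ such that $S$ lies in any prescribed neighbourhood of them once the neck is long enough.
\end{remark}

\begin{remark}
The proof does not determine the dimension of $S$ or the tangent cones of $A$, and it does not exclude that some bubbling accompanies the singularities.
The $A_i$ are invariant under an involution reversing $\phi$.
We make no claim about generic $G_2$--structures.
\end{remark}

\paragraph{Proof idea}
The involution $\iota$ reverses the sign of the Chern--Simons functional, so the equation for $\iota$--invariant instantons can have positive index.
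In our example the index is $12$.
When the neck is infinitely long, the relevant solutions are the connections $A_e$ provided by \cite{JW} on a family of reflexive sheaves $\sE_e$, with $e=(u,t)$ in a polydisc in $\C^5\times\C$.
The sheaf $\sE_e$ is singular exactly if $t=0$.
As $t$ circles the origin, the bundles sweep out a generator of $\pi_6(S^3)$.

For a long but finite neck, consider the invariant instantons which are close to $A_0$ outside two thin tubes; nothing is assumed inside the tubes.
An energy identity and a classification of the sheaves near $\sE_0$ show that they all resemble some $A_e$.
Gluing is needed only near one smooth $A_e$, where it shows that the moduli space covers the polydisc with odd degree.
If the moduli space were proper over the polydisc, then the loop around $t=0$ would bound a surface of smooth connections.
This is topologically impossible, so curvature concentrates in the tubes.
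Since $\phi$ is exact there, the concentration cannot be pure bubbling.

The gluing analysis is an equivariant version of that in \cite{SEW}.
Matching by means of a rigid bundle on the $K3$ surface follows \cite{SEW,WalE}.

\paragraph{Conventions}
A Hermitian metric on a sheaf of rank two is projectively Hermitian Yang--Mills ($\P$HYM) if the trace-free part of $\Lambda F$ vanishes.
It induces an $\SO(3)$--connection.
Over a Calabi--Yau $3$--fold $V$, the pullback of this connection to $S^1\times V$ is a $G_2$--instanton for $\phi=\rd\theta\wedge\omega+\Re\Omega$, and we denote both by the same letter.
We write $x\lesssim y$ if $x\le cy$ with $c$ independent of the parameters being varied.
Subharmonic means $\Delta v\ge0$.

\section{A twisted connected sum with an involution}

In this section we construct $Y$ and the instanton on its neck, and recall two general facts.

\subsection{The building blocks}

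\begin{prop}
There is a hyperk\"ahler $K3$ surface $(D,\omega_I,\omega_J,\omega_K)$ with $\Pic(D,I)=\Z h$ and $\Pic(D,J)=\Z H$, where
\[
  h^2=2,\qquad H^2=6,\qquad h\equiv H \bmod 2,\qquad [\omega_I]\in\R_+h,\qquad[\omega_J]\in\R_+H.
\]
\end{prop}

\begin{proof}
Let $a_1,b_1,a_2,b_2$ be the standard basis of two hyperbolic planes in the $K3$ lattice $\Lambda$.
Set $h:=a_1+b_1$, $v:=a_2+b_2+b_1$ and $H:=2v-h$.
Then $R:=\Z h+\Z v$ is primitive and positive definite, $h\cdot H=0$, $R\cap H^\perp=\Z h$ and $R\cap h^\perp=\Z H$.
Choose $k\in R^\perp\otimes\R$ with $k^2>0$ and $k^\perp\cap\Lambda=R$.
No non-zero element of $\Lambda$ is orthogonal to $h$, $H$ and $k$.
By the surjectivity of the period map \cite{Huy}, there is a hyperk\"ahler structure whose classes are positive multiples of $h$, $H$ and $\pm k$.
Its Picard groups are $R\cap H^\perp$ and $R\cap h^\perp$.
\end{proof}

By \cite{SD}, $(D,I)$ is a double cover of $\P^2$ branched in a smooth sextic, and $(D,J)\subset\P^4$ is the intersection of a quadric $Q$ and a cubic.
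The quadric is smooth, since otherwise it contains a plane and $D$ contains a curve of degree three.
The covering involution $\iota_D$ preserves $\omega_I$ and reverses $\omega_J$ and $\omega_K$.
It is therefore anti-holomorphic for $J$.
Since it has fixed points, it extends to a complex conjugation of $\P^4$, for which $Q$ and the cubic can be taken to be real.

Set $X:=\P^1\times\P^2$.
Choose a general form of bidegree $(2,6)$ whose restriction to $\{\infty\}\times\P^2$ is our sextic, and let
\[
  \pi\colon Z_+\to X
\]
be the double cover branched along it.
Let $\iota_+$ be the covering involution.
Let $Z_-$ be the blow-up of $Q$ along the base curve of a general real pencil of cubic sections containing $D$, and let $\iota_-$ be its complex conjugation.
Both $Z_\pm$ are smooth and fibre over $\P^1$, with $D$ as the anti-canonical fibre over $\infty$.
The classes $[\omega_I]$ and $[\omega_J]$ extend to K\"ahler classes on $Z_+$ and $Z_-$.
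Denote by $z=e^{\ell+i\alpha}$ the affine coordinate on $\P^1$; on $Z_-$ we choose it to be real.

By \cite[Theorem D]{HHN}, $V_\pm:=Z_\pm\setminus D$ carries a Calabi--Yau structure $(\omega_\pm,\Omega_\pm)$ exponentially asymptotic to $\R_+\times S^1\times D$, with hyperk\"ahler triple $(\omega_I,\omega_J,\omega_K)$ and $(\omega_J,\omega_I,-\omega_K)$ respectively.
Equip $Y_\pm:=S^1\times V_\pm$ with $\phi_\pm:=\rd\theta\wedge\omega_\pm+\Re\Omega_\pm$.
Truncate both at $\ell=T+1$ and glue, exchanging $\alpha$ and $\theta$.
This gives a compact manifold $Y_T$ with a closed $G_2$--structure $\tilde\phi_T$, obtained from $\phi_\pm$ by a cut-off near $\ell=T$.
By \cite[Theorem 5.34]{Kov}, see also \cite{CHNP,CGN}, for $T\gg1$ there is a torsion-free $G_2$--structure $\phi_T$ such that, for every $k$,
\[
  \|\phi_T-\tilde\phi_T\|_{C^k}\to0\quad\text{as }T\to\infty.
\]

\begin{prop}
$Y_T$ is simply connected and $\phi_T$ has holonomy $G_2$.
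The maps $(\theta,x)\mapsto(-\theta,\iota_+x)$ on $Y_+$ and $(\theta,x)\mapsto(\theta,\iota_-x)$ on $Y_-$ glue to an involution $\iota$ with $\iota^*\phi_T=-\phi_T$.
\end{prop}

\begin{proof}
Every fibre of $V_\pm\to\C$ has a reduced component, so $V_\pm$ is simply connected \cite[Lemma 1.5]{Nori}.
By van Kampen's theorem so is $Y_T$, and the holonomy is $G_2$ by \cite[Proposition 10.2.2]{Joyce}.

The uniqueness statement \cite[Theorem E]{HHN} gives $\iota_\pm^*\omega_\pm=\pm\omega_\pm$.
Looking at infinity, $\iota_+^*\Omega_+=-\Omega_+$ and $\iota_-^*\Omega_-=-\bar\Omega_-$.
Thus both maps reverse $\phi_\pm$.
On the ends both act by $\iota_D$ on $D$ and reflect one circle, and these two circles are identified by the gluing.
Making the cut-off equivariantly, we have $\iota^*\tilde\phi_T=-\tilde\phi_T$.
The correction $\phi_T-\tilde\phi_T$ is produced by an iteration which is natural under diffeomorphisms and odd under a change of sign of the $3$--form; hence, it has the same symmetry.
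\end{proof}

Note that $\iota$ is an orientation-reversing isometry which preserves $\psi_T$.

\subsection{The instanton on the neck}

Set $\sT:=T\P^2(-1)$; we use the same letter for its pullback to $X$.
Let $\sS$ be the spinor bundle on $Q$ with $c_1=H$.
It has rank two, $c_2(\sS)$ is the class of a line, and $H^1(Q,\End_0\sS)=0$.
Moreover, $\sS(-1)$ has no sections, and no twist of $\sS$ has intermediate cohomology \cite{Ott,Kap}.

\begin{prop}\label{neck}
The bundles $\sF:=\pi^*\sT|_D$ on $(D,I)$ and $\sS|_D$ on $(D,J)$ are $\mu$--stable and determine the same anti-self-dual $\SO(3)$--connection $A_\infty$.
Its holonomy is $\SO(3)$, and $H^*(D,\End_0\sF)=0$.
\end{prop}

\begin{proof}
We have $H^0(\sF(-1))=H^0(\sT(-1))\oplus H^0(\sT(-4))=0$ and $H^0(\sS(-1)|_D)=0$.
Since the Picard groups are cyclic, both bundles are stable.
Both have $4c_2-c_1^2=6$, so their Mukai vectors have square $-2$.
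This gives $H^*(\End_0\sF)=0$.
The connection $A_\infty$ determined by $\sF$ is irreducible, and its holonomy is connected; hence, it is $\SO(3)$.
Because $h\equiv H$ mod $2$, $A_\infty$ also lifts to a Hermitian Yang--Mills connection on $(D,J)$ with $c_1=H$ and $c_2=3$.
By Mukai's theorem \cite[Theorem 6.1.6]{HL}, the corresponding stable bundle is $\sS|_D$.
\end{proof}

In particular, $A_\infty$ has trivial stabiliser.
Consequently, over any connected compact piece containing a fibre far out on an end, a gauge transformation relating two connections $C^k$--close to $A_\infty$ on that fibre, and to a fixed connection on the piece, is $C^{k+1}$--close to the identity.
We use this without further comment to patch gauges along the neck, with constants independent of its length; cf.~\cite[Section 4.4.2]{DK}.
It also shows that a lift of $\iota$ preserving such a connection is unique.

\subsection{Compactness and energy}

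\begin{theorem}[{\cite{Nak}, \cite[Section 3.1]{Tian}}]\label{UN}
Let $\phi_i$ be torsion-free $G_2$--structures converging in $C^\infty_{\rm loc}$, and let $A_i$ be $\phi_i$--instantons with locally bounded energy.
After passing to a subsequence, $|F_{A_i}|^2\vol$ converges to a measure $\mu$.
The set $S:=\{x:\limsup_{r\to0}r^{-3}\mu(B_r(x))>0\}$ is closed and has locally finite $3$--dimensional Hausdorff measure.
Outside $S$, $A_i$ converges in $C^\infty_{\rm loc}$ up to gauge transformations.
\end{theorem}

A $G_2$--instanton satisfies $F_A\wedge\phi=-*F_A$.
If $\phi=\rd\sigma$ on an open set in which $\chi$ has compact support, then Stokes' theorem gives
\begin{equation}\label{energy}
  \int\chi|F_A|^2=\int\rd\chi\wedge\FF{A}\wedge\sigma.
\end{equation}
On $Y_+$, the $\rd\theta$--free part of $F_A\wedge\phi_+=-*F_A$ yields
\begin{equation}\label{theta}
  \FF{A}\wedge\Re\Omega_+=-2|i(\partial_\theta)F_A|^2\vol.
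\end{equation}

\section{A degenerating family of bundles}

We write $\sO(k):=\sO(0,k)$ on $X$.
A curve $\P^1\times\{\mathrm{pt}\}$ is called a horizontal line, and a line in a fibre $\{z\}\times\P^2$ a vertical line.

\subsection{The monad}

A non-zero $q\in\C^3=H^0(\sT)$ vanishes exactly at $[q]\in\P^2$, and does so transversely.
Given $a\in\C$, $q=(1,q_1,q_2)$ and a non-zero linear form $\lambda=\sum\lambda_jx_j$, set $\zeta:=z-a$ and consider the complex
\begin{equation}\label{monad}
  \sO\xrightarrow{\ (q,\ \zeta,\ \lambda)\ }\sT\oplus\sO\oplus\sO(1)\xrightarrow{\ (q\wedge\cdot,\ -\lambda,\ \zeta)\ }\sO(1)
\end{equation}
on $\C\times\P^2$.
We parametrise these data by $e=(u,t)\in\C^5\times\C$, where
\[
  u:=(a,q_1,q_2,\lambda_1-1,\lambda_2)\quad\text{and}\quad t:=\lambda(q).
\]
Let $\sE_e$ be the middle cohomology of \eqref{monad}.

We may assume that $x_0:=(0,[1:0:0])$ is not a branch point of $\pi$.
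Fix an arbitrarily small affine coordinate ball $B$ centred at $x_0$, such that $3B$ misses the branch locus.
Fix a closed polydisc $N$ centred at $e=0$ on which $|a|\le\frac12$, $\lambda\ne0$ and $(a,[q])\in\frac12B$.

\begin{prop}\label{family}
Let $e\in N$.
\begin{enumerate}
\item $\sE_e$ is reflexive of rank two with determinant $\sO(1)$.
It is locally free if $t\neq0$, and singular exactly at $(a,[q])$ if $t=0$.
\item Over $\{\zeta\ne0\}$, the map $\Phi_e(v):=(v,0,-q\wedge v/\zeta)$ is an isomorphism $\sT\to\sE_e$ of determinant one, and $\zeta\Phi_e$ is holomorphic everywhere.
We use $\Phi_e$ to extend $\sE_e$ to $X$.
\item The section $\sigma_e:=(q,0,0)=\Phi_e(q)$ vanishes on the union $C_e$ of the horizontal line $\{q=0\}$ and the vertical line $\{\zeta=\lambda=0\}$.
These meet exactly if $t=0$.
\item The family $(\sE_{(0,t)})_{|t|\le\rho}$ defines an $\SO(3)$--bundle on the $7$--sphere $\partial(\{|t|\le\rho\}\times B)$, which generates $\pi_6(\SO(3))=\Z/12$.
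\end{enumerate}
\end{prop}

\begin{proof}
Both maps in \eqref{monad} have full rank unless $q=\zeta=\lambda=0$.
At such a point the image of the second map is the maximal ideal.
Its kernel thus has depth two, and so has $\sE_e$.
This proves (1).
Statements (2) and (3) follow by inspection, after fixing the sign of the isomorphism $\det\sE_e\cong\sO(1)$.

For $u=0$, the two components of $q$, together with $\zeta$ and $\lambda$, are local coordinates $y_1,\dots,y_4$ near $(t,x)=(0,x_0)$.
The maps become $(y_1,y_2,y_3,y_4)$ and $(-y_2,y_1,-y_4,y_3)$.
Over a small sphere the cohomology at $y$ is the quaternionic orthogonal complement of $y$ in $\mathbf H^2$.
Its frame bundle is $\mathrm{Sp}(2)\to S^7$.
Since $\pi_6(\mathrm{Sp}(2))=0$, this bundle generates $\pi_6(S^3)=\Z/12$ \cite{MT}.
\end{proof}

\subsection{The sheaves near $\sE_0$}

We use the Serre correspondence \cite[Section 4]{Har}.
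A rank two reflexive sheaf $\sE$ on $X$ with determinant $\sO(1)$, together with a section $\sigma$ vanishing on a curve $C$, is the same as an extension
\begin{equation}\label{serre}
  0\to\sO\xrightarrow{\sigma}\sE\to\sI_C(1)\to0.
\end{equation}
As $\sO(-1)$ has no cohomology, the extension is determined by its local class $\vartheta$, which equals $(\det\rd\sigma)^{-1}$ wherever $\sigma$ vanishes transversely.
The sheaf is singular precisely at the zeros of $\vartheta$.
If $C$ is homologous to $C_e$, then it is reduced, and there are two cases.

\emph{$C$ is disconnected.}
Then it consists of a horizontal and a vertical line, and $\vartheta$ is a section of a trivial line bundle on each.
Moreover, $h^0(\sE)=1$ and $\chi(\sE)=1$.

\emph{$C$ is connected.}
Then $C=\{\lambda=g=0\}$ with $\lambda$ linear and $g$ of bidegree $(1,1)$.
The Koszul resolution of $\sI_C$ shows that $\vartheta$ is the restriction of another form $g'$ of bidegree $(1,1)$, and that
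\begin{equation}\label{pencil}
  \sE=\coker\Big(\sO(-1,-1)\xrightarrow{(g',g,\lambda)}\sO\oplus\sO\oplus\sO(-1,0)\Big).
\end{equation}
The sections of $\sE$ vanish on the members of the pencil spanned by $g$ and $g'$ on $\{\lambda=0\}\cong\P^1\times\P^1$.
Its base scheme has length two.
If this scheme is reduced, then near either point $\sE$ is the cokernel of $(y_1,y_2,y_3)\colon\sO\to\sO^3$, for local coordinates $y_j$.
We call this a \emph{simple} singularity.
Otherwise the pencil has exactly one reducible member, and its node is the singular point of $\sE$.

Call $\sigma$ \emph{special} if $C$ is a union of two lines and $\vartheta$ vanishes at their intersection, if there is one.
For a given $C$ such classes $\vartheta$ form a sum of two one-dimensional spaces, one for each line.
So $\sE$ is determined by $C$ and the ratio of the two components of $\vartheta$.
The section $\sigma_e$ is special, and up to scale it is the only section of $\sE_e$ with reducible zero locus.
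Along the horizontal line $\det\rd\sigma_e$ does not depend on $\lambda$, while along the vertical line it is $\pm\rd\zeta\wedge\rd\lambda$.
Scaling $\lambda$ therefore realises each ratio exactly once.
In particular, \emph{$e$ is determined by the isomorphism class of $\sE_e$}.

Say that locally free sheaves \emph{converge} over an open set if, over each relatively compact open subset, they are given by converging transition functions with respect to a fixed cover.

\begin{prop}\label{nearby}
Let $(\sE_j)$ be rank two reflexive sheaves on $X$ with determinant $\sO(1)$, isomorphic to $\sT$ on the general fibre, and without simple singularities.
If they converge to $\sE_0$ over $X\setminus\bar B$, then for $j\gg1$ we have $\sE_j\cong\sE_{e_j}$ with $e_j\to0$.
\end{prop}

\begin{proof}
Since $H^4(X)\to H^4(X\setminus2B)$ is injective, $c_2(\sE_j)=[C_0]$ for $j\gg1$.

\step1{$\sE_j$ has a non-zero section.}
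We have $c_3(\sE_j)\ge0$ by \cite[Proposition 2.6]{Har}, so Riemann--Roch gives $\chi(\sE_j)=1+c_3/2\ge1$.
It suffices to prove $H^2(\sE_j)=0$.
The first direct image of $\sE_j$ on $\P^1$ is torsion, so we only have to show that the second vanishes.
Fix a line $L\subset\P^2$ missing the projection of $\bar B$.
On every $\{z\}\times L$ we have $\sE_0\cong\sO\oplus\sO(1)$: for $z\neq0$ this is a property of $\sT$, and for $z=0$ the section $\sigma_0$ has one zero.
By semicontinuity the same holds for $\sE_j$, and then also on the general line of every fibre.
Hence no fibre of $\sE_j$ maps non-trivially to $\sO(-3)$, and Serre duality proves the claim.

\step2{After scaling, any non-zero sections $\sigma_j$ of $\sE_j$ subconverge outside $2B$ to a non-zero section $\sigma$ of $\sE_0$. For $j\gg1$, $\sigma_j$ vanishes on a curve.}
Use converging Hermitian metrics on $X\setminus\frac32B$, and normalise $\sup_{X\setminus2B}|\sigma_j|=1$.
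Every point of $2B\setminus\frac32B$ is the centre of an affine disc which misses $\frac32B$ and whose boundary lies outside $2B$.
By the maximum principle on these discs, $\sigma_j$ is bounded on $X\setminus\frac32B$.
Montel's theorem gives a non-zero limit, which extends to $X$ because $\sE_0$ is reflexive.
A divisor on which $\sigma_j$ vanishes is a union of fibres, as $H^0(\sT(-1))=0$.
If there were one for infinitely many $j$, then $\sigma$ would vanish on a fibre.
But $H^0(\sE_0(-1,0))=0$ by \eqref{serre}.

\step3{We prove the proposition.}
Since $\sE_j$ has no simple singularities, the discussion above allows us to choose $\sigma_j$ special.
Any limit $\sigma$ then has reducible zero locus, so it is a multiple of $\sigma_0$.
Hence the two lines on which $\sigma_j$ vanishes converge to those of $C_0$.
The ratio of the components of $\vartheta$ can be read off from $\det\rd\sigma_j$ at two points outside $2B$, so it converges as well.
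\end{proof}

\subsection{A vanishing theorem}

\begin{prop}\label{vanish}
We have $H^1(V_-,\End_0\sS)=0$.
If $t\ne0$, then the $\iota_+$--anti-invariant part of $H^1(V_+,\End_0\pi^*\sE_e)$ vanishes.
\end{prop}

\begin{proof}
Write $R^i$ for direct images to $\P^1$ or $\C$.
Since $\C$ is Stein, we have to prove the vanishing of sheaves $R^1$.
By Proposition~\ref{neck}, $R^0\End_0\sS=0$ and $R^1\End_0\sS$ is torsion.
The space of sections of the latter is $H^1(Z_-,\End_0\sS)=H^1(Q,\End_0\sS)=0$.

Set $\sE:=\sE_e$ and $C:=C_e$.
Since $\pi_*\sO=\sO\oplus\sO(-1,-3)$, it remains to show $R^1(\End\sE(-3))=0$ over $\C$.
This sheaf, as well as $R^1\sE(-3)$ and $R^1\sE(-4)$, is torsion, because the corresponding groups vanish for $\sT$.
For $k\in\{-3,-4\}$, \eqref{serre} embeds $R^1\sE(k)$ into $R^1\sI_C(k+1)\cong R^0\sO_C(k+1)$.
The vertical line does not contribute to this sheaf, so it is torsion-free.
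Hence $R^1\sE(k)=0$.
Tensoring \eqref{serre} with $\sE(-4)=\sE^*(-3)$ now embeds $R^1(\End\sE(-3))$ into
\[
  R^1(\sI_C\otimes\sE(-3))\cong R^0(\sE(-3)|_C).
\]
This is torsion-free too, because $\sE\cong\sO\oplus\sO(1)$ on the vertical line.
\end{proof}

\section{$\P$HYM metrics in families}

\begin{theorem}[{\cite[Theorem 1.1]{JW}}]\label{JW}
Let $V$ be an asymptotically cylindrical K\"ahler manifold, and let $\sE$ be a reflexive sheaf on $V$ which is asymptotic to a $\mu$--stable vector bundle.
Then $\sE$ admits a $\P$HYM metric which is exponentially asymptotic, with all derivatives, to a translation-invariant metric, and whose curvature is in $L^2_{\rm loc}(V)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{BS}}]\label{BS}
Let $E$ be a Hermitian holomorphic bundle defined on a K\"ahler manifold outside a closed set of locally finite Hausdorff measure of real codimension four.
Suppose that its curvature is in $L^2_{\rm loc}$ and that the metric is Hermitian Yang--Mills.
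Then $E$ extends to a reflexive sheaf, whose local sections have locally bounded norm, and the metric is smooth wherever this sheaf is locally free.
\end{theorem}

By a local conformal change, Theorem~\ref{BS} also applies to $\P$HYM metrics with smooth determinant.
Fix an invariant, asymptotically translation-invariant metric on $\pi^*\sO(1)$ over $V_+$, and likewise on $\det\sS$ over $V_-$.
All metrics below are normalised to induce these.
Theorem~\ref{JW} provides $\P$HYM metrics $H_{\sT}$ on $\pi^*\sT$ and $H_e$ on $\pi^*\sE_e$ over $V_+$, and one on $\sS$ over $V_-$.
Denote the $\SO(3)$--connections of the last two by $A_e$ and $A_-$.
They are asymptotic to $A_\infty$.

If $\Phi$ is a holomorphic homomorphism between two $\P$HYM bundles with the same determinant, then the Bochner formula reads
\begin{equation}\label{bochner}
  \Delta\log|\Phi|^2=c\,|\Phi|^{-2}|(\nabla\Phi)^\perp|^2.
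\end{equation}
Here $c>0$, and $\perp$ denotes the component orthogonal to $\C\Phi$.

\begin{prop}\label{unique}
Let $H$ be a normalised $\P$HYM metric on the locally free locus of $\pi^*\sE_e$.
If local holomorphic sections have locally bounded norm and $H$ is uniformly equivalent to $H_e$ on the end, then $H=H_e$.
The same holds for $\sS$.
In particular, $A_e$ and $A_-$ are $\iota$--invariant.
\end{prop}

\begin{proof}
Apply \eqref{bochner} to the identity map $\Phi$ from $H_e$ to $H$.
Near a singular point both metrics are bounded on generators and have the same determinant, so $|\Phi|$ grows at most like a negative power of the distance.
Hence $\log|\Phi|^2$ extends to a subharmonic function which is bounded above.
On an asymptotically cylindrical manifold such a function is constant.
Thus $\Phi$ is parallel, and $H=H_e$ because $A_e$ is irreducible.
\end{proof}

\begin{prop}\label{continuity}
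If $e_j\to e$ in $N$, then up to equivariant bundle isomorphisms $A_{e_j}\to A_e$, uniformly with all derivatives on the complement in $V_+$ of any neighbourhood of the singular set of $\pi^*\sE_e$.
\end{prop}

\begin{proof}
The point is a $C^0$ estimate which is uniform in $e$.
Regard $\Phi_e$ as a map from $(\pi^*\sT,H_\sT)$ to $(\pi^*\sE_e,H_e)$ and set $v:=\log|\Phi_e|^2$.
Since $\det\Phi_e=1$, we have $v\ge\log2$.
Moreover, $v\to\log2$ exponentially at infinity, with derivatives.

\step1{We have $v\lesssim1$ on $\{|z|\ge1\}$.}
The function $\log|\zeta\Phi_e|^2$ is subharmonic on all of $V_+$.
The total mass of its Laplacian is the flux of $\log|z|^2$ at infinity, which is independent of $e$.
So $\Delta v\ge0$ has bounded mass on $\{|z|>\frac12\}$.
The trace-free endomorphism
\[
  \eta:=\Phi_e^*\Phi_e/|\Phi_e|^2-\tfrac12\mathrm{id}
\]
depends only on the line spanned by $\Phi_e$; hence, $|\nabla\eta|^2\lesssim\Delta v$ by \eqref{bochner}.
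Fix $L_0\gg1$.
As $A_\infty$ is irreducible, the Poincar\'e inequality on the fibres gives
\[
  \int_{\ell\ge L_0}|\eta|^2\lesssim\int_{\ell\ge L_0}|\nabla\eta|^2\lesssim1.
\]
There is thus an $L_1$, independent of $e$, such that $|\eta|\le\frac12$, and therefore $v\lesssim1$, on half of the volume of $\{L_0\le\ell\le L_1\}$.

On a fixed smooth connected domain in $\{|z|>\frac12\}$ containing this set and $\{|z|=1\}$, write $v$ as a harmonic function minus the Green potential of $\Delta v$.
The potential is non-negative and bounded in $L^1$.
So the harmonic function is positive, and bounded at some point of $\{L_0\le\ell\le L_1\}$.
Harnack's inequality bounds it, and hence $v$, on $\{|z|=1\}$.
The maximum principle on the end completes this step.

\step2{On $\{|z|\le1\}$, away from the singular points, $H_e$ is uniformly equivalent to a smooth family of background metrics.}
The cohomology of \eqref{monad} is an algebraic coherent sheaf on $\C^6\times\C\times\P^2$.
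After twisting by $\sO(k)$, it is generated by finitely many sections $\tau$.
By Step 1 their norms are uniformly bounded on $\{|z|=1\}$.
They are locally bounded and $\Delta\log|\tau|^2\gtrsim-1$, so the maximum principle bounds them on $\{|z|\le1\}$.
This bounds $H_e$ from above, and the fixed determinant then bounds it from below.

\step3{We prove the proposition.}
By the interior estimates \cite[Proposition 1]{BS}, see also \cite[Appendix C]{JW}, $H_{e_j}$ subconverges in $C^\infty_{\rm loc}$ away from the singular points.
The limit satisfies the hypotheses of Proposition~\ref{unique}, so it is $H_e$.
Finally, $\log|\Phi_{e_j}\Phi_e^{-1}|^2-\log2$ is non-negative, subharmonic on $\{|z|\ge1\}$ and decays at infinity.
Its supremum is attained on $\{|z|=1\}$ and tends to zero.
This and the interior estimates give uniform convergence on the end.
\end{proof}

Cutting off $A_e-A_\infty$ and $A_--A_\infty$ near $\ell=T$, we obtain $\iota$--invariant connections $A_e^T$ on $Y_T$.
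If $t=0$, they are singular along two circles.
If $t\neq0$, they are smooth connections on a bundle $P$ which does not depend on $e$, and $F_{A_e^T}\wedge\psi_T\to0$ in every $C^k$ as $T\to\infty$.

\section{Linear analysis}

The linearisation of the instanton equation, with gauge fixing, is the self-adjoint elliptic operator
\[
  L_A(\xi,a):=\big(\rd_A^*a,\ \rd_A\xi+*(\rd_Aa\wedge\psi)\big)
\]
on $\mathfrak{so}(3)$--valued $0$--forms and $1$--forms.
If $A$ is $\iota$--invariant, let $\Gamma^\pm$ be the space of pairs with $\iota^*a=\pm a$ and $\iota^*\xi=\mp\xi$.
Since $\iota$ preserves $\psi$ and reverses the orientation, $L_A$ maps $\Gamma^\pm$ to $\Gamma^\mp$.

\begin{prop}\label{kernel}
$L_{A_\infty}$ on $\R\times T^2\times D$ and $L_{A_-}$ on $Y_-$ have no bounded kernel.
If $t\neq0$, the bounded kernel of $L_{A_e}$ on $Y_+$ is finite-dimensional, consists of exponentially decaying elements, and meets $\Gamma^-$ trivially.
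\end{prop}

\begin{proof}
On the cylinder, $L^2$ is the sum of the non-negative Laplacian of $\R\times T^2$ and of the Laplacians of the deformation complex of $A_\infty$.
The latter are positive by Proposition~\ref{neck}.
Hence $L$ is invertible on the cylinder.
On $Y_\pm$ it is therefore Fredholm, and bounded elements of its kernel decay exponentially \cite{LM}.

On $Y_\pm$ we have $L^2=-\partial_\theta^2+\mathcal D^2$, where $\mathcal D$ is, up to normalisation, the operator $\bar\partial+\bar\partial^*$ on $V_\pm$ with values in the trace-free endomorphisms; cf.~\cite[Section 3]{SEW}.
So an element of the kernel is independent of $\theta$.
Its function components are parallel and vanish.
What remains is a $1$--form on $V_\pm$ whose $(0,1)$--part $\gamma$ satisfies $\bar\partial\gamma=0$ and $\bar\partial^*\gamma=0$.
In the cases at hand $\gamma=\bar\partial\xi$ by Proposition~\ref{vanish}.
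The bundle is simple on the fibres far out, so $\|\xi\|_{L^2}\lesssim\|\gamma\|_{L^2}$ on each of them.
Thus $\xi$ decays, and integration by parts gives $\gamma=0$.
\end{proof}

We pass from such statements to estimates in the usual way.
Schauder theory bounds $\|b\|_{C^{k+1,\alpha}}$ by $\|Lb\|_{C^{k,\alpha}}+\|b\|_{C^0}$, uniformly in $T$.
If the last term cannot be dropped, then normalising a sequence of counterexamples and centring at near-maxima produces a non-zero bounded element of the kernel on $Y_+$, on $Y_-$ or on the cylinder.
The same argument shows that $\rd_A^*\rd_A$ is uniformly invertible for our smooth model connections.
Coulomb gauge relative to them can therefore be achieved on a $C^{k,\alpha}$--neighbourhood of uniform size.

\begin{cor}\label{isolated}
A $G_2$--instanton on $\R\times T^2\times D$, or on $Y_-$, which is sufficiently $C^{1,\alpha}$--close to $A_\infty$, respectively $A_-$, is gauge equivalent to it.
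\end{cor}

\begin{proof}
In Coulomb gauge the difference $a$ satisfies $\|a\|_{C^{1,\alpha}}\lesssim\|L(0,a)\|_{C^{0,\alpha}}\lesssim\|a\|_{C^{1,\alpha}}^2$.
\end{proof}

\section{Stretching the neck}

The open set $U:=S^1\times\pi^{-1}(B)\subset Y_+$ consists of two tubes, which are exchanged by $\iota$.
Set $Y_T^\circ:=Y_T\setminus U$.
For a connection $A$ on $P$ define
\[
  \dist(A):=\inf_g\|g^*A-A_0^T\|_{C^2(Y_T^\circ)},
\]
where $g$ ranges over the bundle isomorphisms over $Y^\circ_T$.
Call $A$ \emph{invariant} if $\iota^*A$ is gauge equivalent to $A$.

\begin{prop}\label{stretch}
Let $\delta>0$ be sufficiently small.
Suppose that $T_i\to\infty$ and that $A_i$ is an invariant $G_2$--instanton on $(Y_{T_i},\phi_{T_i})$ with $\dist(A_i)\le\delta$.
Then there is an $e\in N$ such that, along a subsequence and up to gauge transformations, $A_i-A_e^{T_i}\to0$ in $C^k(Y^\circ_{T_i})$ for every $k$.
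If $t\ne0$, this holds in $C^k(Y_{T_i})$.
\end{prop}

\begin{proof}
We work in gauges in which $A_i$ is $2\delta$--close to $A_0^{T_i}$ on $Y_{T_i}^\circ$, and abbreviate $F_i:=F_{A_i}$.

\step1{On $Y_-$, $A_i$ converges locally to $A_-$. On every unit piece of the neck at distance at least $L$ from both ends, $A_i$ is within $\epsilon(L)+o(1)$ of $A_\infty$ up to gauge, where $\epsilon(L)\to0$ as $L\to\infty$.}
Any limit taken on $Y_-$, or centred at points moving away from both ends, is covered by Corollary~\ref{isolated}.
Elliptic regularity upgrades the convergence to every $C^k$.

\step2{On compact subsets of $Y_+$, the energy of $A_i$ is bounded and $\int|i(\partial_\theta)F_i|^2\to0$.}
A slightly larger pair of tubes has $H^2=H^3=0$, so $\phi_{T_i}$ has converging primitives there.
The energy bound follows from \eqref{energy}, with $\rd\chi$ supported outside $\bar U$.

Choose a compactly supported $2$--form $\tau$ on $V_+$ such that $\Theta:=\Re\Omega_+-\rd\tau$ vanishes near $\pi^{-1}(\bar B)$.
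Both $A_0$ and $\Theta$ are pulled back from $V_+$, so $\FF{A_0}\wedge\Theta=0$.
By Stokes' theorem, for $L\gg1$,
\[
  \int_{\ell\le L}\FF{i}\wedge\Re\Omega_+
  =\int_{\ell\le L}\big(\FF{i}-\FF{A_0}\big)\wedge\Theta
  =\int_{\ell=L}\mathrm{CS}(A_i,A_0)\wedge\Theta,
\]
where $\mathrm{CS}$ is the Chern--Simons form.
The right-hand side is unchanged by gauge transformations close to the identity.
By Step 1 it is at most $\epsilon'(L)+o(1)$ in absolute value, with $\epsilon'(L)\to0$.
Since $\phi_{T_i}\to\phi_+$, the identity \eqref{theta} holds for $A_i$ up to an error $o(1)|F_i|^2$.
Let $i\to\infty$ and then $L\to\infty$.

\step3{There is a reflexive sheaf $\sE$ on $V_+$, with finite singular set $\Sigma\subset\pi^{-1}(\bar B)$ and a normalised $\P$HYM metric, such that $A_i$ subconverges in $C^\infty_{\rm loc}(S^1\times(V_+\setminus\Sigma))$ to the pullback of its connection.}
Apply Theorem~\ref{UN} on $Y_+$.
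We obtain $\mu$, $S\subset\bar U$ and a limit $A$.
The connection $A_i$ is Yang--Mills, so its stress-energy tensor is divergence-free.
Testing this with $f\partial_\theta$, for $f$ compactly supported, gives
\[
  \Big|\int(\partial_\theta f)|F_i|^2\Big|\lesssim\|\rd f\|_{L^\infty}\int_{\operatorname{supp}f}|i(\partial_\theta)F_i|\,|F_i|+o(1)\to0.
\]
Hence $\mu$ is $S^1$--invariant, and $S=S^1\times S'$ with $S'$ of finite $2$--dimensional Hausdorff measure.
By Step 2, $i(\partial_\theta)F_A=0$.
The holonomy around the $S^1$--factor therefore stabilises the restriction $A'$ of $A$ to $\{\theta=0\}$.
As $A'$ is close to $A_\infty$ on the end, this holonomy is trivial.
So $A$ is the pullback of $A'$, which is Hermitian Yang--Mills.
The restrictions of the $A_i$ to $\{\theta=0\}$ lift to $\mathrm U(2)$ with determinant $\pi^*\sO(1)$; hence, so does $A'$.
Theorem~\ref{BS} provides $\sE$, and $A'$ extends smoothly to $V_+\setminus\Sigma$.

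It remains to see that $S'\subset\Sigma$.
The identity \eqref{energy} also holds for $A$.
Indeed, its right-hand side does not depend on the choice of primitive, and we can choose $\sigma$ to vanish along $S^1\times\Sigma$.
Cutting off at distance $r$ from this set then produces an error bounded by the energy within distance $2r$, which tends to zero.
The right-hand sides of \eqref{energy} for $A_i$ converge to that for $A$.
Therefore $\mu=|F_A|^2\vol$, which has density zero outside $S^1\times\Sigma$.

\step4{For some $e\in N$, $A'$ is gauge equivalent to $A_e$.}
On the fibres with $\ell\ge L_0$ the bundle $\pi^*\sT$ is simple and rigid, uniformly so, and $\sE$ is close to it.
On each of them there is thus a unique isomorphism $\pi^*\sT\to\sE$ of determinant one close to the identity.
These depend holomorphically on $z$.
They form an isomorphism $\Phi$ over the end, which is bounded and has bounded inverse.

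Since $A'$ is invariant and $V_+\setminus\Sigma$ is simply connected, $\iota_+$ lifts to $\sE$, compatibly with the determinant and uniquely up to sign.
By fibrewise simplicity we can choose the sign so that $\Phi$ is equivariant.
The lift is then an involution.
It acts trivially over the ramification divisor on the end, and hence over the whole of this connected divisor, which misses $\Sigma$.
So $\sE$ descends, and with the help of $\Phi$ extends, to a reflexive sheaf $\sE'$ on $X$.

The sheaf $\sE'$ has no simple singularities.
Over a small $5$--sphere around such a point its frame bundle would be $\mathrm{SU}(3)\to S^5$, the non-zero element of $\pi_4(S^3)=\pi_4(\SO(3))=\Z/2$.
But by Step 3 the $A_i$ converge on this sphere, and their bundle extends over the ball.

Consider sheaves $\sE'_j$ arising in this way from a sequence $\delta_j\to0$.
Their Dolbeault operators, their lifts of $\iota_+$ and their maps $\Phi$ converge to those of $\pi^*\sE_0$ outside $\pi^{-1}(\bar B)$.
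This yields converging local holomorphic frames, which can be averaged to be invariant.
So $\sE'_j$ converges to $\sE_0$ over $X\setminus\bar B$.
By Proposition~\ref{nearby}, if $\delta$ is small enough, then $\sE'\cong\sE_e$ with $e\in N$.
Proposition~\ref{unique} identifies $A'$ with $A_e$.

\medskip
In particular, $\Sigma\subset\pi^{-1}(\frac12B)$, and $\Sigma$ is empty if $t\ne0$.
Patching the gauges from Steps 1 and 3 finishes the proof.
\end{proof}

\section{The degree argument}

Fix $\delta$ as in Proposition~\ref{stretch}, and so small that $\dist(A)\le\delta$ forces the stabiliser of $A$ to be trivial.
By Proposition~\ref{continuity} there is a polydisc $N_\rho:=\{|u|\le\rho,|t|\le\rho\}$ in the interior of $N$ on which $\dist(A_e^T)\le\delta/2$ for $T\gg1$.

Let $\cB$ be the Hilbert manifold of gauge equivalence classes of $L^2_7$ connections $A$ on $P$ with $\dist(A)<\delta$.
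The invariant classes form a submanifold $\cU$, modelled on the invariant parts of the Coulomb slices.
Over $\cU$,
\[
  s(A):=*(F_A\wedge\psi_T)
\]
is a Fredholm section of the bundle of coclosed anti-invariant $1$--forms.
At a zero its linearisation has the same kernel and cokernel as $L_A\colon\Gamma^+\to\Gamma^-$.

\subsection{A map to the polydisc}

Set $W:=\{\ell\le L_0\}\setminus U\subset Y_+$.
The gauge equivalence class of $A_e|_W$ determines $e$.
Indeed, an equivalence between $A_e$ and $A_{e'}$ over $W$ lifts on the slice $\{\theta=0\}$ to a holomorphic isomorphism of determinant one.
This extends over $\pi^{-1}(B)$ by reflexivity, and equals $\pm\Phi_{e'}\Phi_e^{-1}$ for $|z|>1$ by fibrewise simplicity.
Hence $\sE_e\cong\sE_{e'}$.

By Proposition~\ref{continuity}, $N$ thus embeds into the space of connections over $W$ modulo gauge, equipped with the $C^0$ distance.
By Tietze's theorem there is a continuous map $\kappa$ from this space to $\C^5\times\C$ with
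\[
  \kappa(A_e)=e\quad\text{for all }e\in N.
\]
We regard $\kappa=(u,t)$ as a map on $\cB$, and set
\[
  \cK_T:=s^{-1}(0)\cap\kappa^{-1}(N_\rho)\subset\cU.
\]
Proposition~\ref{stretch} has the following consequences for $T\gg1$.
\begin{enumerate}
\item[(a)] Every $A\in\cK_T$ satisfies $\dist(A)\le\frac34\delta$.
\item[(b)] Every $A\in\cK_T$ with $|t(A)|\ge\rho/2$ is, up to gauge, $o(1)$--close to $A^T_{\kappa(A)}$ in $C^k(Y_T)$.
\end{enumerate}

\begin{prop}\label{degree}
Set $e_1:=(0,\frac34\rho)$ and let $T\gg1$.
The zeros of $s$ with $\kappa$ near $e_1$ are transverse, have index $12$, and lie in one component of $\cU$.
The map $\kappa|_{s^{-1}(0)}$ has odd degree at $e_1$.
\end{prop}

\begin{proof}
Let $m$ be the dimension of the bounded kernel of $L_{A_{e_1}}$ in $\Gamma^+$.
Choose a linear map $\Pi\colon\Gamma^+\to\R^m$ which is injective on this kernel and is given by integration against compactly supported sections on $Y_+$.
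Let $L_T$ be the operator associated with $A^T_{e_1}$ and $\phi_T$.

\step1{The map $L_T\oplus\Pi\colon C^{2,\alpha}\Gamma^+\to C^{1,\alpha}\Gamma^-\oplus\R^m$ has a uniformly bounded inverse.}
By Proposition~\ref{kernel} and the argument following it, $\|b\|\lesssim\|L_Tb\|+|\Pi b|$ on $\Gamma^+$ and $\|b\|\lesssim\|L_Tb\|$ on $\Gamma^-$.
The second estimate shows that $L_T\colon\Gamma^+\to\Gamma^-$ is onto, and that the non-zero eigenvalues of $L_T^2$ are bounded away from zero.
Cutting off the kernel on $Y_+$ gives an $m$--dimensional subspace of $\Gamma^+$ on which $\|L_Tb\|_{L^2}=o(1)\|b\|_{L^2}$.
Hence $\dim\ker L_T|_{\Gamma^+}\ge m$, and $L_T\oplus\Pi$ is onto.

\step2{The invariant instantons near $A_{e_1}^T$ form a family $A_T(c)$, parametrised by $c$ in a fixed ball in $\R^m$.}
For $A=A^T_{e_1}+a$ and $(\xi,a)\in\Gamma^+$ consider the equations
\[
  \rd_{A^T_{e_1}}^*a=0,\qquad \rd_A\xi+*(F_A\wedge\psi_T)=0,\qquad\Pi(\xi,a)=c.
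\]
Their non-linear part is quadratic, with uniform bounds.
By Step 1 and the contraction mapping principle, they have a unique solution in a fixed $C^{2,\alpha}$--ball.
It depends continuously on $c$, has norm $\lesssim|c|+o(1)$, and is transverse.
The Bianchi identity forces $\xi=0$.
By the uniqueness of Coulomb gauge, every invariant instanton in a fixed neighbourhood of $A^T_{e_1}$ is of this form.
By (b) this includes all zeros with $\kappa$ near $e_1$.

\step3{We have $m=12$, and $c\mapsto\kappa(A_T(c))$ converges uniformly to a local homeomorphism taking $0$ to $e_1$.}
For $e$ near $e_1$, write $A_e=A_{e_1}+a_e$ in Coulomb gauge on $Y_+$ and set $c(e):=\Pi(0,a_e)$.
This is continuous by Proposition~\ref{continuity}.
The cut-off of $a_e$ solves the equations of Step 2 for $c=c(e)$ up to an error $o(1)$.
So $\kappa(A_T(c(e)))\to e$ uniformly, and $e\mapsto c(e)$ is injective.
Conversely, let $c$ be small.
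By Proposition~\ref{stretch}, $A_T(c)$ subconverges to some $A_e$.
Then $e$ is near $e_1$, so the convergence is global and $c=c(e)$.
Thus $e\mapsto c(e)$ is a continuous injection whose image contains a neighbourhood of $0$.
The claim follows from invariance of domain, and it implies the proposition.
\end{proof}

\subsection{The obstruction class}

\begin{prop}\label{class}
There is a class $w\in H^1(\cB;\Z/2)$ which, for $T\gg1$, agrees on a neighbourhood of $\cK_T\cap\{|t|\ge\rho/2\}$ with the pullback under $t$ of the generator of $H^1(\C^*;\Z/2)$.
\end{prop}

\begin{proof}
For $[A]\in\cB$ choose an isomorphism $g$ over $Y_T^\circ$ with $\|g^*A-A_0^T\|_{C^2}<\delta$.
Any two such choices are $C^0$--close.
In a family they can therefore be made continuously, and uniquely up to homotopy.
Identify $B$ with one component of $\{0\}\times\pi^{-1}(B)$.
Then $[A]$ determines an extension over $B$ of a fixed bundle on $\partial B$.
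The space of such extensions is homotopy equivalent to $\Omega^6B\SO(3)$.
Each of its components has first homology $\pi_6(\SO(3))=\Z/12$; the class of a loop is the bundle it defines on $S^7=(S^1\times B)\cup(D^2\times\partial B)$.
Reduction modulo two defines $w$.

Consider the loop $A^T_{(0,t)}$, $|t|=\rho$.
By Proposition~\ref{continuity} the isomorphisms $g$ extend over the disc $|t|\le\rho$.
The resulting bundle on $S^7$ is hence the one in Proposition~\ref{family}(4), and $w$ is non-zero on this loop.
By (b), near $\cK_T\cap\{|t|\ge\rho/2\}$ linear interpolation gives a homotopy in $\cB$ from the inclusion to $A\mapsto A^T_{\kappa(A)}$.
Since a polydisc with $\{t=0\}$ removed retracts onto our loop, the assertion follows.
\end{proof}

\begin{prop}\label{noncompact}
For $T\gg1$, $\cK_T$ is not compact.
\end{prop}

\begin{proof}
Suppose that it is.
We restrict to the component of $\cU$ from Proposition~\ref{degree}, on which $s$ has index $12$.
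Choose finitely many sections $s_j$ which span the cokernel of the linearisation along $\cK_T$.
The zero set of $s+\sum\epsilon_js_j$ is a finite-dimensional manifold near $\cK_T\times\{0\}$.
Restrict to a compact neighbourhood in it, and fix a generic small $(\epsilon_j)$.
This gives a smooth $12$--manifold $M$, arbitrarily close to $s^{-1}(0)$, on which $\kappa$ is proper over the interior of $N_{0.9\rho}$.
By Proposition~\ref{degree} the degree of $\kappa$ on $M$ is odd.
This persists if we replace $\kappa|_M$ by a close smooth approximation.

By Sard's theorem we can choose $u_1$ near $0$ and $r$ near $\frac34\rho$ such that
\[
  \Xi:=M\cap\{u=u_1,\ |t|\le r\}
\]
is a compact surface with boundary $\partial\Xi=\Xi\cap\{|t|=r\}$.
The map $t\colon\partial\Xi\to\{|t|=r\}$ has the same degree modulo two as $\kappa$.
By Proposition~\ref{class}, $w$ is non-zero on $\partial\Xi$.
This is absurd, because $w$ is defined on $\Xi$.
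\end{proof}

\subsection{Non-removability}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $T\gg1$ and set $Y:=Y_T$.
If the curvature were uniformly bounded on $\cK_T$, then every sequence in $\cK_T$ would subconverge smoothly, and by (a) its limit would lie in $\cK_T$.
By Proposition~\ref{noncompact} there is thus a sequence $(A_i)$ in $\cK_T$ with $\|F_{A_i}\|_{L^\infty}\to\infty$.
Its energy is a topological constant, so Theorem~\ref{UN} provides $\mu$, $S$ and a limit $A$ with $F_A\in L^2$.
The set $S$ is not empty.
It is contained in $\bar U$, because the curvature is bounded on $Y^\circ_T$.

Suppose that $F_A\in L^{7/2}$.
Since $S$ has finite $3$--dimensional Hausdorff measure, there are cut-off functions $\beta_j$ which vanish near $S$, equal one outside sets $S_j$ of volume tending to zero, and have $\|\rd\beta_j\|_{L^4}\lesssim1$.
Then
\[
  \int|\rd\beta_j|\,|F_A|^2\lesssim\|F_A\|_{L^{8/3}(S_j)}^2\to0.
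\]
The form $\phi_T$ is exact on a neighbourhood of $\bar U$.
Let $\chi$ be supported there and equal to one near $\bar U$.
Applying \eqref{energy} to $\beta_j\chi$ and letting $j\to\infty$ shows that \eqref{energy} holds for $A$ and $\chi$.
It also holds for $A_i$, and the right-hand sides converge.
Hence $\int\chi\,\rd\mu=\int\chi|F_A|^2$, and so $\mu=|F_A|^2\vol$.
By H\"older's inequality, for every $x\in Y$,
\[
  r^{-3}\mu(B_r(x))\lesssim\|F_A\|^2_{L^{7/2}(B_r(x))}\to0\quad\text{as }r\to0.
\]
This means that $S$ is empty, a contradiction.
\end{proof}

\end{document}
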